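# The energy range of the cup-length estimate for Lagrangian intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the intersection points, transverse or not, of a closed Lagrangian submanifold $L$ with its Hamiltonian images of bounded Hofer energy. We prove the cup-length estimate below a topological constant $\sigma_*(L)$, which is at least the rationality constant and is positive for many irrational $L$. In dimension at least six we show that this constant cannot be enlarged in general. In particular, the estimate can fail at arbitrarily small energy, hence below the least area of a holomorphic disc. For product tori in $\mathbb C^n$, $n\ge3$, we find the exact minimal number of intersections at every energy.

## §1 Introduction and main results

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n\ge4$ which is closed or tame (for instance $\mathbb C^n$), and let $L\subset M$ be a closed connected Lagrangian submanifold. A compactly supported function $H:[0,1]\times M\to\mathbb R$ generates a flow $\varphi^t$ through $\omega(\cdot,X_{H_t})=dH_t$. Hofer's distance $d(\varphi,id)$ is the infimum of
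$$\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$$
over all $H$ with $\varphi^1=\varphi$. We use $\mathbb Z_2$ coefficients. The cup-length $\mathrm{cl}(L)$ is the largest $k+1$ such that some $k$ cohomology classes of positive degree have nonzero product. We ask for which energies the degenerate Arnold inequality
$$\sharp(L\cap\varphi(L))\ge \mathrm{cl}(L)\tag{1.1}$$
holds.

Floer [F1] and Hofer [H] proved (1.1) for all $\varphi$ when $\omega$ vanishes on $\pi_2(M,L)$. In general, let $\hbar(L)$ be the supremum over $J$ of the least area of a nonconstant $J$-holomorphic sphere or disc with boundary on $L$. Chekanov [Ch] bounded the number of *transverse* intersections from below by the total Betti number when $d(\varphi,id)<\hbar(L)$. Following Schwarz [S], Liu [Li] proved (1.1) when $L$ is rational, that is $\omega(\pi_2(M,L))=\sigma(L)\mathbb Z$, and $d(\varphi,id)<\sigma(L)$.

Kislev and Shelukhin [KS] extended Chekanov's theorem to the spectral norm $\gamma(\varphi)\le d(\varphi,id)$. They suggested that a cup-length estimate should hold whenever $\gamma(\varphi)<\hbar(L)$ ([KS, Remark 50]; see [AAC, §1.1] and also [Go1]). Under this hypothesis Alizadeh, Atallah and Cant [AAC] found $\mathrm{cl}(L)$ distinct *action values*, for semipositive $M$ convex at infinity. They deduced (1.1) for rational $L$ and $\gamma(\varphi)<\sigma(L)$. Without an energy bound, degenerate forms of the Arnold conjecture have recently been disproved, for fixed points in [J], [O], [JY] and for two Clifford tori in [Go3].

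Let $\mu$ be the Maslov class. Put $I_n=[3-n,\,2n-2]$ for $n\ge3$, and $I_2=[0,3]$. Define $\sigma_*(L)\in[0,\infty]$ as the infimum of the positive numbers among
$$\omega(A)\quad(A\in\pi_2(M,L),\ \mu(A)\in I_n),\qquad \omega(B)\quad(B\in\pi_2(M),\ 3-n\le c_1(B)<0).$$
The classes $B$ contribute nothing if $M$ is semipositive.

**Theorem 1.1.** *If $d(\varphi,id)<\sigma_*(L)$, then $\sharp(L\cap\varphi(L))\ge\mathrm{cl}(L)$. If $M$ is closed and semipositive, it suffices that $\gamma(\varphi)<\sigma_*(L)$.*

For rational $L$ we have $\sigma_*(L)\ge\sigma(L)$, and the ratio can be arbitrarily large. Let $T(a_1,\dots,a_n)\subset\mathbb C^n$ be the product of circles enclosing areas $a_i$. For $b\ge n+1$, the torus $T(1,\dots,1,b)$ has $\sigma_*=1$, which is its displacement energy. In contrast, $\sigma=1/q$ if $b$ is rational with denominator $q$, and $\sigma$ is undefined if $b$ is irrational.

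The next theorem identifies the condition which replaces rationality. Put $\Gamma_0=\omega(\ker\mu)\subset\mathbb R$, and let $N_L\ge0$ generate $\mu(\pi_2(M,L))$.

**Theorem 1.2.** *Let $n\ge3$.*

(a) *If $\Gamma_0$ is discrete, then $\sigma_*(L)>0$.*

(b) *If $\Gamma_0$ is dense, there are $\varphi$ with $d(\varphi,id)$ arbitrarily small and $\sharp(L\cap\varphi(L))\le2$. If also $1\le N_L\le n-1$, one can have $\sharp(L\cap\varphi(L))=1$.*

*Hence, if $\mathrm{cl}(L)\ge3$, then (1.1) holds on a Hofer neighbourhood of the identity if and only if $\Gamma_0$ is discrete.*

For example, take a small rescaled copy of $T(1,\sqrt2,\sqrt3)$ in a Darboux ball of any closed six-manifold. It meets some Hamiltonian images of arbitrarily small energy in a single point, although its cup-length is $4$ over every field. So (1.1) is false in general below $\hbar(L)$, for both norms.

To state the exact count, put
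$$\nu(L,E)=\min\{\sharp(L\cap\varphi(L))\mid d(\varphi,id)<E\}.$$
For a set of integers $D=\{d_0<\dots<d_k\}$, let $N(D,E)$ be the least number of blocks in a partition of $\{0,\dots,k\}$ with the following property. There are real numbers $c_0<\dots<c_k<c_0+E$ and classes $A_0,\dots,A_k\in\pi_2(M,L)$ such that
$$c_i-\omega(A_i)=c_j-\omega(A_j),\qquad \big|(d_i-\mu(A_i))-(d_j-\mu(A_j))\big|\le n-2\tag{1.2}$$
whenever $i$ and $j$ are in the same block. Write $N(E)=N(\{0,\dots,n\},E)$.

We also use two positive constants. The first, $\hbar_*(L)\ge\hbar(L)$, is defined in §2. The second, $w(L)$, measures the size of a Weinstein neighbourhood and is defined in §5.

**Theorem 1.3.** *Let $n\ge3$ and $\mathrm{cl}(L)=n+1$.*

(a) *$\nu(L,E)=N(E)$ for $0<E\le\min(\hbar_*(L),w(L))$.*

(b) *If $M$ is semipositive and $\sigma_*(L)<w(L)$, then $\nu(L,E)<\mathrm{cl}(L)$ for every $E>\sigma_*(L)$.*

(c) *Let $L=T(a_1,\dots,a_n)$ and $a=\min a_i$. Then $\nu(L,E)=N(E)$ for $0<E\le a$, and $\nu(L,E)=0$ for $E>a$. Moreover, $\nu(L,E)\ge\mathrm{cl}(L)$ if and only if $E\le\sigma_*(L)$.*

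The lower bounds combine the moduli spaces of [S] and [Li], the action windows of [Ch], [KS] and [AAC], and the grading of local Floer homology. Gradings were used to separate degenerate fixed points in [LO] and [Go2].

The upper bounds rest on Takens' fusion of critical points [T], as do the examples in [J] and [Go3]. The closest construction is that of Jiao and Yuan [JY], who merge fixed points whose actions and indices match after recapping by spheres. We merge intersection points of arbitrary Lagrangians at an arbitrarily small cost in energy. This is possible because all the large motions in our construction preserve $L$, and so act on $\varphi$ by conjugation.

## §2 Floer strips with boundary conditions in an action window

We identify classes in $\pi_2(M,L)$ having the same $\omega$ and $\mu$, and write them additively. For spheres, $\mu=2c_1$. We use the standard transversality, compactness and gluing theorems for Floer's equation. If $M$ is not compact, tameness keeps all curves considered in a compact set.

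For a compatible $J$, let $\hbar_*(J)$ be the infimum of the areas of nonconstant $J$-holomorphic spheres and discs on $L$ with $\mu\le n+1$. Put $\hbar_*(L)=\sup_J\hbar_*(J)$.

**Lemma 2.1.** $\hbar_*(L)\ge\sigma_*(L)$.

*Proof.* Choose $J$ for which all simple discs and spheres are regular. The dimension formulas give $\mu\ge3-n$ for simple discs and $c_1\ge3-n$ for simple spheres.

By Lazzarini's theorem [La], the homology class of a nonconstant $J$-disc is a positive integer combination of classes of simple $J$-discs. If the disc has $\mu\le n+1$, so does one of these simple discs. Its Maslov index lies in $[3-n,n+1]\subset I_n$, so its area is at least $\sigma_*(L)$.

A sphere with $\mu\le n+1$ covers a simple sphere with $\mu\le n+1$. The latter has either $3-n\le c_1<0$ or $\mu\in[0,n+1]\subset I_n$. Again its area is at least $\sigma_*(L)$. ∎

A *chord* of $H$ is a flow line $x:[0,1]\to M$ with ends on $L$. Chords correspond bijectively to points of $L\cap\varphi^1(L)$. A *capping* of $x$ is a half-disc $v$ bounded by $x$ and a path in $L$, taken up to the identification above. The action of $\tilde x=(x,v)$ is
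$$\mathcal A_H(\tilde x)=\int_0^1H_t(x(t))\,dt-\int v^*\omega .$$
A *Floer strip* is a finite energy solution of
$$\partial_su+J_t(u)(\partial_tu-X_{H_t}(u))=0,\qquad u(s,0),\,u(s,1)\in L.\tag{2.1}$$
If it runs from $\tilde x$ to $\tilde y=\tilde x\#u$, its energy is $\mathcal A_H(\tilde x)-\mathcal A_H(\tilde y)$.

Nondegenerate capped chords have an integer degree, and such a strip has index $|\tilde x|-|\tilde y|$. We normalize the degree so that the half-discs defining $\Phi$ in §3 have index $n-|\tilde x|$. Recapping gives
$$\mathcal A_H(\tilde x\#A)=\mathcal A_H(\tilde x)-\omega(A),\qquad|\tilde x\#A|=|\tilde x|-\mu(A).\tag{2.2}$$

Fix $J$ and numbers $E<E'<\hbar_*(J)$. We make all moduli spaces regular by generic small perturbations of $J$ and of the Hamiltonian terms. These change the energy estimates by arbitrarily small amounts.

**Lemma 2.2.** *Consider a moduli space of solutions of (2.1), or of a domain-dependent version of it, with energy at most $E'$. Suppose its expected dimension is at most $n+1$ when parameters are included and point constraints and translations are ignored. Then no bubbling occurs in it.*

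*Proof.* Let $J'$ be close enough to $J$. By Gromov compactness, every nonconstant $J'$-disc or $J'$-sphere of area at most $E'$ has $\mu\ge n+2$. Suppose a limit has a bubble. Discard all bubbles and all point constraints. The expected dimensions of the spaces containing the remaining components add up to at most $(n+1)-(n+2)<0$. These spaces are regular, so this is impossible. ∎

Now suppose that $H$ has finitely many chords. Let $U\subset[0,1]\times M$ be a union of disjoint thin tubes around their graphs.

**Lemma 2.3.** *There is $\delta>0$ such that, for all data $(H',J'_t)$ sufficiently $C^\infty$-close to $(H,J)$, every Floer strip of energy less than $\delta$ satisfies $(t,u(s,t))\in U$ for all $(s,t)$.*

*Proof.* Otherwise, after translations, there are strips $u_i$ whose data tend to $(H,J)$, whose energies tend to $0$, and for which $(t_i,u_i(0,t_i))\notin U$. There is no energy for a bubble. So a subsequence converges locally to an $s$-independent solution. This is a chord of $H$ whose graph leaves $U$, a contradiction. ∎

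Choose $0<\eta<\min(\delta,E'-E)/4$. Take $H'$ close to $H$ with nondegenerate chords. Every capped chord of $H'$ is then close to a unique capped chord $\tilde x$ of $H$, and we may assume that their actions differ by less than $\eta$. We say that it belongs to the *cluster* of $\tilde x$ and has *level* $\mathcal A_H(\tilde x)$.

By Lemma 2.3, a strip of energy less than $\delta$ joins two members of one cluster. Every other strip lowers the level by at least $\delta-2\eta>\delta/2$.

Let $I$ be an open interval of length less than $E$. Let $CF^I_*(H')$ consist of the finite sums of capped chords of $H'$ with level in $I$. Strips between these have energy less than $E'$. By Lemma 2.2, counting rigid strips defines a differential
$$\partial=\partial_0+\partial_1 ,$$
where $\partial_0$ preserves each cluster and $\partial_1$ lowers the level by more than $\delta/2$. Denote the homology by $HF^I_*(H')$, and the $\partial_0$-homology of the cluster of $\tilde x$ by $HF_*^{loc}(\tilde x)$. Then
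$$HF^I_*(H')=\bigoplus_{\mathcal A_H(\tilde x)\in I}HF^{loc}_*(\tilde x)\qquad\text{if }|I|\le\delta/2.\tag{2.3}$$
This holds even if the action spectrum is dense.

## §3 Local homology and the cup product

**Lemma 3.1.** *If $HF^{loc}_d(\tilde x)$ and $HF^{loc}_{d'}(\tilde x)$ are both nonzero, then $|d-d'|\le n-2$.*

*Proof.* The group is the local Floer homology of an isolated intersection point of $L$ and $\varphi^1(L)$. It is independent of the auxiliary data and invariant under deformations which keep the point uniformly isolated (see [P], and [Gi, §3] for the same arguments for periodic orbits).

In a suitable Darboux chart the two Lagrangians are the zero section and the graph of $dg$, where $g$ has an isolated critical point. Deform $g$ to a small positive multiple of itself. For a $C^2$-small Morse function and a suitable almost complex structure, Floer strips correspond bijectively to gradient lines [F2]. So, up to a shift of degree, our group is the local Morse homology of $\pm g$.

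Local Morse homology lies in degrees $0,\dots,n$. It is nonzero in degree $0$ only at a local minimum, and in degree $n$ only at a local maximum. In those two cases it vanishes in all other degrees [MW, Chapter 8]. Thus its support is a single degree or lies in $[1,n-1]$. ∎

Call $D=\{0=d_0<\dots<d_k=n\}$ a *cup sequence* if there are classes $\alpha_j\in H^{d_j-d_{j-1}}(L)$ with $\alpha_1\cup\dots\cup\alpha_k\ne0$. By Poincaré duality there is a cup sequence with $k+1=\mathrm{cl}(L)$.

Fix a cup sequence. By Thom's theorem, the Poincaré dual of $\alpha_j$ is represented by a smooth map $Z_j\to L$ from a closed manifold, which we take generic. Since $\dim Z_j<n$, its image misses the starting points of the chords of $H$. Choose the tubes $U$ so thin that their closures miss $\{0\}\times Z_j$.

Counting strips with $u(0,0)\in Z_j$ defines
$$m_j:CF^I_*(H')\to CF^I_{*-(d_j-d_{j-1})}(H').$$
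This is a chain map, because the moduli spaces involved have unconstrained dimension at most $d_j-d_{j-1}+1\le n+1$, so that Lemma 2.2 applies. The strips counted leave $U$. Hence
$$m_j\text{ lowers the level by more than }\delta/2.\tag{3.1}$$

For $M$ closed and semipositive, let $c(H)$ be the spectral invariant of $[M]$, and let $\bar H$ generate the inverse flow. Then $\gamma(\varphi)$ is the infimum of $c(H)+c(\bar H)$ over all $H$ generating $\varphi$.

**Proposition 3.2.** *Suppose that $\|H\|<E$, or that $M$ is closed and semipositive and $c(H)+c(\bar H)<E$. Then there is an interval $I$ of length less than $E$ such that, for $H'$ close enough to $H$, the map $m_1\cdots m_k:HF^I_n(H')\to HF^I_0(H')$ is nonzero.*

*Proof.* First let $\|H\|<E$. Put $E_-=\int\min H_t\,dt$ and $E_+=\int\max H_t\,dt$. Take any open interval $I\supset[E_-,E_+]$ of length less than $E$. Consider (2.1) with the Hamiltonian $\vartheta(s)H'$, where $\vartheta$ is a cut-off function. At an end where $\vartheta=0$, the singularity is removable.

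Let $\vartheta$ increase from $0$ to $1$. A solution is then a capping of its limit chord. If $\tilde x$ is the resulting capped chord, the energy is at most $E_+-\mathcal A_{H'}(\tilde x)$, up to a small error. Counting rigid solutions gives a cycle $\Phi\in CF_n^I(H')$.

Let $\vartheta$ decrease from $1$ to $0$. Consider solutions starting at $\tilde x$ which close up its capping to a disc with $\omega=\mu=0$. Their energy is at most $\mathcal A_{H'}(\tilde x)-E_-$, up to a small error. Counting rigid ones gives a cocycle $\Psi:CF^I_0(H')\to\mathbb Z_2$. In both cases Lemma 2.2 excludes bubbling. We claim that
$$\Psi(m_1\cdots m_k\Phi)=1.\tag{3.2}$$

Take compactly supported cut-off functions $\vartheta_R$, $R\ge0$, each first nondecreasing and then nonincreasing, with $\vartheta_0=0$. For large $R$, let $\vartheta_R$ equal $1$ on $[0,(k+1)R]$, with the two preceding cut-offs at its ends. Consider pairs $(R,u)$, where $u$ solves the equation for $\vartheta_RH'$ and
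$$\omega(u)=\mu(u)=0,\qquad u((k+1-j)R,0)\in Z_j\quad(j=1,\dots,k).$$
The energy of $u$ is at most $\|H\|$ plus a small error. The unconstrained dimension is $n+1$, so there is no bubbling. With the constraints, the pairs form a one-manifold.

At $R=0$ the solutions are constant, and their number is $\langle\alpha_1\cup\dots\cup\alpha_k,[L]\rangle=1$ modulo $2$. By compactness and gluing, the ends $R\to\infty$ correspond to the broken configurations counted on the left of (3.2). The energy estimates put the levels of all intermediate chords in $I$. This proves (3.2) and the first case.

For the second case we use the continuation elements of [KS, proof of Theorem E], as outlined in [AAC, §1.3.2]. Choose $c_+>c(H)$, $c_->c(\bar H)$ and $\epsilon>0$ such that $g=c_++c_-$ satisfies $g+2\epsilon<E$. Put $I_0=(-g-\epsilon,\epsilon)$ and $I=I_0+c_+$. Let $K$ be a very small Hamiltonian with nondegenerate chords.

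In the Hamiltonian Floer complexes of small perturbations of $H$ and $\bar H$, choose cycles $z_\pm$ representing $[M]$ with action less than $c_\pm$. Counting strips with one interior puncture asymptotic to $z_\pm$, with Hamiltonian terms of arbitrarily small curvature, gives degree-preserving maps
$$HF^{I_0}(K)\xrightarrow{\ z_+\ }HF^{I}(H')\xrightarrow{\ z_-\ }HF^{I_0+g}(K).$$
Moving a boundary marked point past the puncture shows that these maps commute with each $m_j$. Bringing the two punctures together shows that their composition is multiplication by the pair-of-pants product of $z_-$ and $z_+$. This product is homologous, below action $g$, to the standard unit cycle of a small Hamiltonian. So the composition is the natural map which changes the window.

Every curve in these cobordisms has its input and output in corresponding windows, so its energy is less than $E'$. The unconstrained dimensions are at most $n+1$. Thus Lemma 2.2 applies throughout.

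Both $I_0$ and $I_0+g$ contain $0$, and the natural map takes the class $\Phi$ of $K$ in the first window to that in the second. By (3.2) for $K$, we get $\Psi(z_-\,m_1\cdots m_k\,z_+\Phi)=1$. Hence $m_1\cdots m_k\neq0$ on $HF^I_n(H')$. ∎

**Theorem 3.3.** *Let $D$ be a cup sequence and $E\le\hbar_*(L)$. If $d(\varphi,id)<E$, or if $M$ is closed and semipositive and $\gamma(\varphi)<E$, then*
$$\sharp(L\cap\varphi(L))\ge N(D,E).$$

*Proof.* We may assume that the intersection is finite. Decreasing $E$ does not decrease $N(D,E)$, so we may also assume $E<\hbar_*(J)$ for some $J$. Proposition 3.2 gives nonzero classes $y_j\in HF^I_{d_j}(H')$ with $y_{j-1}=m_jy_j$.

Let $\ell_j$ be the infimum, over cycles representing $y_j$, of the highest level occurring in the cycle. By (3.1), $\ell_{j-1}\le\ell_j-\delta/2$. So the intervals
$$I^j=I\cap(\ell_j-\delta/4,\ \ell_j+\delta/4)$$
are disjoint and arranged in increasing order.

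Represent $y_j$ by a cycle whose levels are below $\ell_j+\delta/4$. Its projection to $CF^{I^j}$ is not a boundary, since otherwise $y_j$ would have a representative with all levels at most $\ell_j-\delta/4$. By (2.3), there is a capped chord $\tilde x_j$ of $H$ with
$$c_j:=\mathcal A_H(\tilde x_j)\in I^j,\qquad HF^{loc}_{d_j}(\tilde x_j)\ne0.$$
In particular $c_0<\dots<c_k<c_0+E$.

Partition $\{0,\dots,k\}$ according to the underlying chord of $\tilde x_j$. For each block fix one capping $\tilde x$ of that chord, and write $\tilde x=\tilde x_j\#A_j$. By (2.2), $\tilde x$ has action $c_j-\omega(A_j)$ and nonzero local homology in degree $d_j-\mu(A_j)$. Lemma 3.1 now gives (1.2). So there are at least $N(D,E)$ distinct chords. ∎

## §4 Merging intersection points

In this section $n\ge3$. We first describe a local model. Let $k\ge2$ and $e_1,\dots,e_k\in\{1,\dots,n-1\}$. On $\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ put
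$$G(s,y,z)=a(s)y+Q_s(z),\qquad a(s)=\prod_{i=1}^k(s-i).$$
Here $Q_s$ is a smooth family of quadratic forms such that $Q_i$ is nondegenerate of index $e_i-1$.

The critical points of $G$ are exactly the points $(i,0,0)$. They are nondegenerate, of index $e_i$ and value $0$. They lie inside the ellipsoid
$$B=\{\rho\le1\},\qquad\rho=(2s-k-1)^2/k^2+y^2+|z|^2.$$
Note also that
$$G(s,\lambda^2y,\lambda z)=\lambda^2G(s,y,z).\tag{4.1}$$

**Lemma 4.1.** *There is a smooth function $G^\flat$ which equals $G$ outside a compact subset of the interior of $B$ and has exactly one critical point.*

*Proof.* We use the coning argument of [T]. Take polar coordinates $r=\sqrt\rho$ and $\theta\in\partial B$ about the centre of $B$. We claim that on $\partial B$
$$\partial_\theta G=0\ \Longrightarrow\ G\,\partial_rG>0.\tag{4.2}$$
At such a point $dG=\tau\,d\rho$ with $\tau\ne0$. We have $(y,z)\ne0$, because at the two poles $dG=a(s)\,dy$ is not a multiple of $ds$. Evaluating on $2y\partial_y+z\cdot\partial_z$ gives $2G=\tau(4y^2+2|z|^2)$. So $G$ and $\partial_rG$ both have the sign of $\tau$, which proves the claim. By compactness, (4.2) holds on a collar $r_0\le r\le1$.

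Fix $r_1\in(r_0,1)$. Choose a smooth nondecreasing $\kappa:[0,1]\to[r_0,1]$ which is constant near $0$ and equals $r$ for $r\geq r_1$. Choose a smooth nondecreasing $h$ which equals $e^{-1/r^2}$ near $0$, equals $1$ near $1$, and has $h'>0$ on $(0,r_1]$. On $B$ set
$$G^\flat(r,\theta)=h(r)\,G(\kappa(r),\theta).$$
This function is smooth, and it is flat at the centre. Suppose $r>0$ and $\partial_\theta G^\flat=0$. Then $\partial_rG^\flat=h'G+h\kappa'\partial_rG$ is nonzero by (4.2), since $h'$ and $\kappa'$ are nonnegative and not both zero. ∎

Let $p,q$ be transverse intersection points of $L$ and a Lagrangian $L'$. A *square* from $p$ to $q$ is a map $u:[0,1]^2\to M$ whose bottom side lies in $L$, whose top side lies in $L'$, and whose left and right sides map to $p$ and $q$. It has an area $\omega(u)$ and a Maslov–Viterbo index $\mu(u)$. We use three standard facts.

1. Suppose $L'$ is the graph of $df$ in a Weinstein chart. Consider the *thin square* formed by the fibre segments over a path from $p$ to $q$. With a suitable orientation convention, fixed once and for all, it has
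$$\omega(u)=f(q)-f(p),\qquad\mu(u)=\operatorname{ind}q-\operatorname{ind}p.\tag{4.3}$$
The two signs agree because a positively oriented planar lune has positive area and index $1$.
2. Attaching a disc of class $A$ along the bottom side adds $(\omega(A),\mu(A))$.
3. Suppose $L'$ is moved by a Hamiltonian which vanishes, together with its differential, at $p$ and $q$, and that $L'$ stays transverse to $L$ at these points. Then extending $u$ by the trace of its top side changes neither $\omega(u)$ nor $\mu(u)$.

**Proposition 4.2.** *Let $L'$ be a closed Lagrangian meeting $L$ in a finite set, and let $p_1,\dots,p_k$ be distinct transverse intersection points. Suppose there are $e_i\in\{1,\dots,n-1\}$ and squares $u_i$ from $p_i$ to $p_{i+1}$ with*
$$\omega(u_i)=0,\qquad\mu(u_i)=e_{i+1}-e_i .$$
*Then for every $\epsilon>0$ there are Hamiltonian diffeomorphisms $\psi,\chi$ with $\psi(L)=L$ and $d(\chi,id)<\epsilon$, such that $L\cap\chi\psi(L')$ is obtained from $L\cap L'$ by replacing $p_1,\dots,p_k$ with one point. The generating Hamiltonians vanish near the other intersection points.*

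*Proof.* Since $n\ge3$, there is an embedded arc $\alpha:[0,k+1]\to L$ with $\alpha(i)=p_i$ which misses the other intersection points, and whose restriction to $[i,i+1]$ is homotopic rel ends to the bottom side of $u_i$.

Choose coordinates $(s,y,z)$ on $L$ in which $\alpha(s)=(s,0,0)$. Extend them to a Weinstein chart $O\subset T^*\mathbb R^n$ with fibre coordinates $\xi=(\xi_s,\xi_y,\xi_z)$, in which $L$ is the zero section.

Let $C$ bound $|a|$ on $[0,k+1]$ and $|\partial_yG^\flat|$ on $B$. Multiply $G$ (hence $a$ and $Q_s$), $G^\flat$ and $C$ by one small positive constant, so that the rectangle
$$W=\{(s,0,0;\,0,\xi_y,0)\mid 0\le s\le k+1,\ |\xi_y|\le C\}$$
lies in $O$. Let $\Lambda$ be the graph of $dG$ in $O$. It meets $W$ exactly in the arc
$$\beta(s)=(s,0,0;\,0,a(s),0).$$

In Steps 1–4 we move $L'$ by Hamiltonian isotopies which fix $L$ pointwise. We keep the notation $L'$ for the image, and carry the squares along by fact 3.

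*Step 1: make $L'=\Lambda$ near each $p_i$.* Both germs are transverse to the zero section. So they are graphs over the fibre, of the form $(s,y,z)=p_i+\nabla F(\xi)$, where $F$ and $dF$ vanish at $0$. Take the difference of the two functions $F$ as a Hamiltonian, cut off near $p_i$. It vanishes together with its differential on $L$. With the appropriate sign, its flow carries one germ to the other through germs transverse to $L$.

*Step 2: make $L'$ contain $\beta([1,k])$.* For small $r>0$, choose an embedded arc $\beta_0:[1-r,k+r]\to L'$ such that:

- $\beta_0(s)=\beta(s)$ for $|s-i|\le r$;
- $\beta_0$ meets $L$ only at the $p_i$;
- $\beta_0|_{[i,i+1]}$ is homotopic in $L'$, rel ends, to the top side of $u_i$.

We may regard $u_i$ as a homotopy from $\alpha$ to $\beta_0$ over $[i,i+1]$. Let $v_i$ be the thin square from $\alpha$ to $\beta$ over the same interval. By (4.3), it has area $0$, and index $e_{i+1}-e_i$ with respect to $(L,\Lambda)$.

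Following $u_i$ backwards and then $v_i$ gives a homotopy $\beta_t$ from $\beta_0$ to $\beta$, of total area zero over each $[i,i+1]$. Make it stationary for $|s-i|\le r$ and for $t$ near $0$ and $1$. Since $2+n<2n$ and $3<2n$, general position lets us assume that each $\beta_t$ is embedded and meets $L$ only at the $p_i$.

Let $S_i(t)$ be the area swept over $[i,i+1]$ up to time $t$. It has compact support in $(0,1)$. We cancel it by a spiral, as in [JY, Lemma 2.7]. Take a small Darboux ball about $\beta(i+r/2)$ which misses $L$, and in which every $\beta_t$ is the same segment of the first real axis. Give this segment the second complex coordinate
$$\Omega^{-1/2}b(s)\big(\zeta(t)\cos\Omega s\pm2\sqrt{-1}\,S_i(t)\sin\Omega s\big).$$
Here $b$ is a bump function with $\int b^2=1$, and $\zeta\in C_c^\infty(0,1)$ equals $1$ on the support of $S_i$. For large $\Omega$ the new segment stays in the ball, so the arcs remain embedded. The displayed plane curve encloses area $\pm S_i(t)$. With the right sign, the swept area is now zero for every $t$.

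It follows that the one-form $\omega(\partial_s\beta_t,\partial_t\beta_t)\,ds$ has a primitive which vanishes near every $s=i$. Extend this primitive, affinely in the normal directions, to a function $K_t$ with $dK_t=\omega(\cdot,\partial_t\beta_t)$ along $\beta_t$. Cut it off so that its support misses $L$. Its flow carries $\beta_0$ to $\beta$ through the arcs $\beta_t$.

*Step 3: make $L'=\Lambda$ near $\beta([0,k+1])$.* The square $u_i$, extended by the trace of Step 2, is homotopic to $v_i$ with its sides fixed. So $v_i$ has index $e_{i+1}-e_i$ with respect to both $(L,L')$ and $(L,\Lambda)$. Hence the paths of Lagrangian planes $TL'$ and $T\Lambda$ along $\beta|_{[i,i+1]}$, which agree near the ends, have relative Maslov index zero.

Both planes contain $\dot\beta$. Their reductions in the symplectic normal bundle $\dot\beta^{\,\omega}/\mathbb R\dot\beta$ therefore also have relative Maslov index zero, and so are homotopic rel ends. Lift such a homotopy to a family $P_t(s)\in Sp(2n-2)$ which is the identity for $t=0$ and for $s$ near the ends.

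In Darboux coordinates along $\beta$, the path $t\mapsto P_t(s)$ is generated by quadratic forms in the $2n-2$ symplectic normal variables, depending on $(t,s)$. Regard these forms as a Hamiltonian near $\beta$, cut off away from $L$. Its flow fixes $\beta$ and acts by $P_t(s)$ on the symplectic normal bundle. After applying it, $L'$ is tangent to $\Lambda$ along $\beta([1,k])$.

Near this arc, $L'$ is now the graph of some $dF$ in a Weinstein chart of $\Lambda$. We can take $F$ and $dF$ to vanish on the arc, and then $F$ vanishes near each $p_i$. The fibre translation by $-dF$ fixes the arc, and its Hamiltonian can be cut off away from $L$. It makes $L'=\Lambda$ near $\beta([1-r',k+r'])$ for some $r'>0$.

Finally, choose a vector field on $\Lambda$, compactly supported away from $L$, whose time-one map stretches this last arc onto $\beta([0,k+1])$. Extend it to a Hamiltonian vector field supported away from $L$, and apply its flow.

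*Step 4: remove the other sheets of $L'$ from $W$.* The set $(L'\cap W)\setminus\beta([0,k+1])$ is compact by Step 3, and it misses $L$. Since $n+2<2n$, a generic small Hamiltonian perturbation supported near this set makes it empty.

Let $\psi$ be the composition of the maps of Steps 1–4. Returning to the original meaning of $L'$, we have an open set $V$ with
$$W\subset V\subset O,\qquad\psi(L')\cap V=\Lambda\cap V.$$

*Step 5: merge the points.* For small $\lambda>0$ put
$$G_\lambda(s,y,z)=\lambda^2G^\flat(s,y/\lambda^2,z/\lambda).$$
This function has exactly one critical point. By (4.1), it equals $G$ outside
$$B_\lambda=\{(s,\lambda^2y,\lambda z)\mid(s,y,z)\in B\}.$$
On $B_\lambda$, the derivatives of both $G$ and $G_\lambda$ satisfy
$$\partial_s=O(\lambda^2),\qquad\partial_z=O(\lambda),\qquad|\partial_y|\le C.$$

Fix a cut-off function $\varrho$ supported in $V$ and equal to $1$ near $W$. For small $\lambda$ and all $t\in[0,1]$, the graph of $(1-t)\,dG+t\,dG_\lambda$ over $B_\lambda$ lies in the interior of $\{\varrho=1\}$.

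Let $\chi$ be the time-one map of $\pm\varrho\cdot(G_\lambda-G)$, with the sign for which the flow adds $t\,d(G_\lambda-G)$ in the fibres. It carries the part of $\Lambda$ over $B_\lambda$ to the graph of $dG_\lambda$, and it fixes all other points of $\psi(L')$. So it replaces $p_1,\dots,p_k$ with one intersection point. Its energy is $O(\lambda^2)$. ∎

## §5 The proofs of the main results

A Morse function is *self-indexing* if its value at each critical point is the index of that point. Let $w(L)$ be the supremum of those $w$ for which there are a self-indexing Morse function $f_0$ on $L$ and a Weinstein neighbourhood of $L$ containing the graphs of $t\,df_0$ for all $0\le t\le w$. Clearly $w(L)>0$.

**Theorem 5.1.** *If $n\ge3$ and $0<E\le w(L)$, then $\nu(L,E)\le N(E)$.*

*Proof.* Take a partition, numbers $c_j$ and classes $A_j$ which realize $N(E)$. Choose $f_0$ and $w>c_n-c_0$ as in the definition of $w(L)$. Choose a smooth function $h$ with $h(j)=c_j$ and $0<h'<w$, and put $f=h\circ f_0$. Then $f$ is Morse, and its critical points of index $j$ have value $c_j$.

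Pull back $f-c_0$ to the Weinstein neighbourhood, and cut it off outside the graphs of $t\,df$, $0\le t\le1$. This gives $\varphi_0$ with
$$\varphi_0(L)=\operatorname{graph}(df),\qquad d(\varphi_0,id)\le c_n-c_0<E.$$

Group the critical points according to the block containing their index. For $p$ of index $j$, write $A(p)=A_j$. By (1.2), we can choose a constant for each group so that
$$e(p)=\operatorname{ind}p-\mu(A(p))+\text{const}\ \in\{1,\dots,n-1\}.$$
For $p,q$ in one group, attach a disc of class $A(p)-A(q)$ to a thin square from $p$ to $q$. By (4.3) and (1.2), the resulting square has area $0$ and index $e(q)-e(p)$.

Apply Proposition 4.2 in turn to each group with more than one point. By fact 3, the squares of the remaining groups keep their areas and indices. At each stage, if $L'=\varphi(L)$, then
$$\chi\psi(L')=\chi\psi\varphi\psi^{-1}(L),\qquad d(\chi\psi\varphi\psi^{-1},id)<d(\varphi,id)+\epsilon ,$$
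because $\psi(L)=L$ and $d$ is bi-invariant. For small $\epsilon$ the final map has energy less than $E$. It has one intersection point for each nonempty group. ∎

*Proof of Theorem 1.1.* Choose a finite $E\le\sigma_*(L)$ which exceeds the relevant norm of $\varphi$. Choose a cup sequence $D$ with $k+1=\mathrm{cl}(L)$. By Lemma 2.1 and Theorem 3.3, it is enough to show that $N(D,E)=k+1$.

Suppose $i<j$ lie in one block, and put $A=A_j-A_i$. Since $1\le d_j-d_i\le n$, condition (1.2) gives
$$0<\omega(A)=c_j-c_i<\sigma_*(L),\qquad3-n\le\mu(A)\le2n-2 .$$
This contradicts the definition of $\sigma_*(L)$. So every block has one element. ∎

*Proof of Theorem 1.2.* (a) Only finitely many Maslov indices occur in the definition of $\sigma_*(L)$. So the areas which occur lie in finitely many cosets of $\Gamma_0$, and they cannot accumulate at $0$.

(b) Let $0<E\le\min(w(L),\hbar(L))$. Choose $A_j\in\ker\mu$ such that the numbers $c_j=\omega(A_j)$ satisfy $0<c_0<\dots<c_n<E$. The two blocks $\{0,\dots,n-2\}$ and $\{n-1,n\}$ satisfy (1.2), so $N(E)\le2$.

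If $1\le N_L\le n-1$, choose instead $A_j$ with $\mu(A_j)=N_L\lfloor j/N_L\rfloor$. The areas of such classes form a dense coset of $\Gamma_0$, so the same inequalities for $c_j=\omega(A_j)$ can be arranged. Now $0\le j-\mu(A_j)\le n-2$ for all $j$, and $N(E)=1$.

Theorem 5.1 gives the required maps. The intersection is nonempty by Theorem 3.3. The last assertion follows from (a), (b) and Theorem 1.1. ∎

*Proof of Theorem 1.3.* (a) Since $\mathrm{cl}(L)=n+1$, the set $\{0,\dots,n\}$ is a cup sequence. Combine Theorems 3.3 and 5.1.

(b) We may assume $\sigma_*(L)<E\le w(L)$. By semipositivity there is a class $A$ with $0<\omega(A)<E$ and $3-n\le\mu(A)\le2n-2$. Let $j$ be the element of $\{1,\dots,n\}$ nearest to $\mu(A)$. Then $|j-\mu(A)|\le n-2$.

Take $A_0=0$, $A_j=A$, and numbers $0=c_0<\dots<c_n<E$ with $c_j=\omega(A)$. The block $\{0,j\}$, together with singletons, satisfies (1.2). So $\nu(L,E)\le N(E)\le n$.

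(c) For the standard complex structure, a holomorphic disc on $L$ has area $\sum l_ia_i$ with integers $l_i\ge0$. So $\hbar_*(L)\ge a$.

Action-angle coordinates identify $(\mathbb C\setminus0)^n$ with $\{\xi_i>-a_i\}\subset T^*(\mathbb R/\mathbb Z)^n$. Let $g$ be a Morse function on $\mathbb R/\mathbb Z$ with two critical points, of values $0$ and $1$, and with $g'>-1-\epsilon$. Then $f_0=\sum g(\theta_i)$ is self-indexing, and the graph of $t\,df_0$ lies in this chart for $0\le t\le a/(1+\epsilon)$. So $w(L)\ge a$, and (a) applies for $E\le a$.

The smallest circle factor, and hence $L$, can be displaced with any energy greater than $a$. So $\nu(L,E)=0$ for $E>a$. The final assertion follows from this, (b) and Theorem 1.1. ∎

**Example 5.2.** Let $n\ge3$, let $q$ be a positive integer, and let $L=T(q,\dots,q,q+1)$. The pairs $(\omega(A),\mu(A))$ fill $\mathbb Z\times2\mathbb Z$. Thus $\sigma(L)=\sigma_*(L)=1$, whereas $\hbar(L)=q$.

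Condition (1.2) can be met exactly when the $c_j$ in each block are congruent modulo $\mathbb Z$. So a block has at most $\lceil E\rceil$ elements. Conversely, put $m=\lceil(n+1)/\lceil E\rceil\rceil$. The values $c_j=\lfloor j/m\rfloor+\epsilon\,(j\bmod m)$, with $\epsilon$ small, give $m$ blocks. Therefore
$$\nu(L,E)=\left\lceil\frac{n+1}{\lceil E\rceil}\right\rceil\quad(0<E\le q),\qquad\nu(L,E)=0\quad(E>q).$$
So even for rational $L$, the constant $\sigma(L)$ in Liu's theorem cannot be replaced by $\hbar(L)$.

**Remark 5.3.** Theorems 1.1 and 3.3 hold for $n=2$, but the general position arguments of §4 need $n\ge3$. We do not know the optimal constant in dimension four. Nor do we know whether the sphere classes in the definition of $\sigma_*(L)$ are needed when $M$ is not semipositive.
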